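# The sharp sum-product exponent for Ahlfors regular sets, and Furstenberg sets via sumsets of scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal exponent in the discretized sum-product theorem for Ahlfors regular sets of every dimension $s\in(0,1)$. It is $5s/3$ for $s\le 1/3$, it is $2s-s^2$ for $1/3\le s\le 1/2$, and it is $(1+s)/2$ for $s\ge1/2$. The proof uses a new entropy method for incidences. The method shows that the mutual information between a random point and a random line through it is at least the size of the sumset of the scales at which they branch. Together with Mann's theorem, this also gives a short proof of the Furstenberg set theorem of Ren and Wang, in a stronger form that is again sharp.

## 1. Introduction

Let $|E|_r$ be the number of half-open cubes of the grid $r\mathbb Z^d$ that meet $E$. We use three definitions.

- A *$(\delta,s,C)$-measure* is a finitely supported probability measure with $\mu(B(x,r))\le Cr^s$ for all $x$ and all $r\ge\delta$. A *$(\delta,s,C)$-set* is a set that carries such a measure.
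- A set $E\subset\mathbb R$ is *$(\delta,\bar s,C)$-thin* if $|E\cap B(x,R)|_r\le C(R/r)^{\bar s}$ for all $x$ and all $\delta\le r\le R\le1$. This is a bound on Assouad dimension. Every set is $(\delta,1,4)$-thin.
- A set is *$(\delta,s,C)$-regular* if it is a $(\delta,s,C)$-set and is $(\delta,s,C)$-thin. A compact Ahlfors $s$-regular set has this property for all $\delta$, with a fixed $C$.

The discretized sum-product problem of Katz and Tao [KT] asks for the largest $\theta$ such that $\max(|A+A|_\delta,|AA|_\delta)\ge\delta^{-\theta+o(1)}$ for all $(\delta,s,C)$-sets $A\subset[1,2]$.

### Previous results

Bourgain [B] proved $\theta>s$. Guth, Katz and Zahl [GKZ] gave a short proof with an explicit gain.

For general sets, the best lower bound is $5s/4$ when $s\le2/3$. It comes from Elekes' argument [E] and the Furstenberg set theorem of Ren and Wang [RW], which builds on work of Orponen and Shmerkin [OS1]. For $s\ge2/3$, Fu and Ren [FR] obtained $(1+s)/2$, and this value is an upper bound for every $s$ [MO]. Cushman and O'Regan [CO] reached $29s/23$ for $s\le1/2$ when the scale is allowed to vary. They note that it is unclear whether to expect $2s$ for small $s$. For finite sets of reals, the exponent $2$ was recently disproved in [BSSZ].

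For regular sets with $s\le1/2$, O'Regan [OR] obtained $4s/3$ from a projection theorem of Orponen [O]. Orponen and Shmerkin [OS2] raised this to $3s/2$, using a Furstenberg estimate for sticky "spread-out" configurations. Cohen, Shmerkin, Wang and Zakharov [CSWZ] removed the stickiness hypothesis and gave broader sum-product statements. To my knowledge, no exponent above $3s/2$ was known.

### New results

Put
$$
\theta(s)=\begin{cases}5s/3,&0<s\le1/3,\\ 2s-s^2,&1/3\le s\le1/2,\\ (1+s)/2,&1/2\le s<1.\end{cases}
$$

**Theorem 1.** Let $0<s<1$ and $\gamma>0$.

(a) For every $C$ and all small $\delta$, every $(\delta,s,C)$-regular set $A\subset[1,2]$ satisfies
$$\max(|A+A|_\delta,|AA|_\delta)\ge\delta^{-\theta(s)+\gamma}.$$

(b) There is $C$ such that, for all small $\delta$, some $(\delta,s,C)$-regular set $A\subset[1,2]$ satisfies
$$\max(|A+A|_\delta,|AA|_\delta)\le\delta^{-\theta(s)-\gamma}.$$

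The new range is $s<1/2$. For $s\ge1/2$, part (a) can also be deduced from [OS2], and part (b) is a regular version of a known example.

We identify the line $y=w+uv$ in the $(u,y)$-plane with the pair $\ell=(v,w)$.

**Theorem 2.** Let $0<s\le\bar s\le1$, $0<t\le2$, $C\ge1$ and $\gamma>0$. There is $\epsilon>0$ such that the following holds for small $\delta$. Let $\mathcal L\subset[-4,4]^2$ be a $(\delta,t,\delta^{-\epsilon})$-set. For each $\ell\in\mathcal L$, let $U_\ell\subset[-4,4]$ be a $(\delta,s,\delta^{-\epsilon})$-set that is $(\delta,\bar s,C)$-thin. Then
$$F=\{(u,w+uv):\ell=(v,w)\in\mathcal L,\ u\in U_\ell\}$$
satisfies
$$|F|_\delta\ge\delta^{-s-\omega+\gamma},\qquad \omega=\min\Big\{t,\ \frac{t+s/\bar s}{2},\ 1\Big\}.$$
The exponent is sharp for all $s,\bar s,t$.

The case $\bar s=1$ is the discretized Furstenberg theorem of [RW]. The case $\bar s=s$ is a planar case of [OS2, CSWZ]. The intermediate cases appear to be new. The proof uses none of these results, nor Bourgain's theorem, nor Fourier analysis. Apart from standard facts about entropy, it uses only Mann's theorem and the arithmetic removal lemma.

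**Corollary 3.** Given $s\le\bar s$, $C$ and $\gamma>0$, there is $\epsilon>0$ such that, for small $\delta$, every $(\delta,\bar s,C)$-thin $(\delta,s,\delta^{-\epsilon})$-set $A\subset[1,2]$ satisfies
$$|A+A|_\delta|AA|_\delta\ge\delta^{-\min\{3s,\ 2s+s/(2\bar s),\ 1+s\}+\gamma}.$$

*Proof.* Apply Theorem 2 to the lines $(1/a,b)$ with $a,b\in A$, taking $U_{(1/a,b)}=aA$ and $t=2s$. Then $F\subset AA\times(A+A)$. ∎

For $s<2/3$, any bound $\bar s<1$ therefore improves on the exponent $5s/4$, and $\bar s\le1/2$ gives $3s/2$.

**Proposition 4.** Let $0<s<1$.

(a) For small $\delta$, there is a $\delta$-separated $(\delta,s,O(1))$-set $A\subset[1,2]$ with $\#A\asymp\delta^{-s}$ and $|A+A|_\delta+|AA|_\delta=O(\delta^{-3s/2})$.

(b) For every $\gamma>0$, there is an Ahlfors $s$-regular set $A$ such that $A+A$ and $AA$ both have upper box dimension at most $7s/4+\gamma$.

So the exponent $2s$ fails even when the scale may vary. For $s<1/2$, regular sets expand strictly more than general sets. We do not determine the exponent for general sets when $s<2/3$. It lies between $5s/4$ and $\min\{3s/2,(1+s)/2\}$.

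### The method

Take a random point $p=(u,y)$ on a random line $\ell=(v,w)$, and write numbers in a large base $q$. Let $\mathcal I$ be the set of digits of $u$ that remain random when $\ell$ is known. Let $\mathcal J$ be the set of digits of $v$ that remain random when $p$ is known.

Slide the point by about $q^{-a}$, turn the line about it by about $q^{-b}$, then slide back and turn back. The result is a vertical translation of size about $q^{-a-b}$. A telescoping argument shows that, for most $(a,b)\in\mathcal I\times\mathcal J$, these moves almost preserve the local distribution. The vertical coordinate therefore has an almost uniform digit in position $a+b$. This leads to an inequality of the form
$$I(p;\ell)\gtrapprox\#(\mathcal I+\mathcal J),$$
where only popular sums up to the final scale are counted.

Summing entropy over scales follows Hochman and Shmerkin [HS]. The anisotropic boxes we use appear in the work of Cohen, Pohoata and Zakharov [CPZ]. The commutator step is in the spirit of the high entropy method of Einsiedler and Katok [EK].

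## 2. Conventions

In Sections 2–6, $q=2^L$ is large, $\eta=L^{-1/2}$, and $n$ is large in terms of $q$. Logarithms and entropies are in base $q$, so $\log 2=\eta^2$. We write $[x]_k=q^{-k}\lfloor q^kx\rfloor$, coordinatewise for vectors. Implicit constants may depend on $s,\bar s,t,C$. They depend on $q$ only when written $O_q$.

We use three facts about entropy.

**(E1) Rounding.** If $\xi$ takes $O(1)$ values once $\zeta$ is given, then $H(\xi\mid\zeta)=O(\eta^2)$. An integer-valued variable with first absolute moment $O(1)$ also has entropy $O(\eta^2)$.

**(E2) Change of measure.** Let $P'=P(\cdot\mid\Omega')$ on a finite probability space. Let $(\mathcal F_k)$ be a filtration, and let $\xi_k$ be $\mathcal F_{k+1}$-measurable. Write $P(\xi_k\mid\mathcal F_k)$ for the conditional probability of the realized value. Then the $P'$-conditional law of $\xi_k$ given $\mathcal F_k$ has entropy
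$$\mathbb E'[-\log P(\xi_k\mid\mathcal F_k)\mid\mathcal F_k]-D_k,$$
where $D_k\ge0$ and $\sum_k\mathbb E'D_k\le-\log P(\Omega')$. Here $D_k$ is the relative entropy of the two conditional laws. The bound is the chain rule together with data processing.

**(E3) Continuity.** Let $\xi$ take values in a fixed finite set, and let $f$ be a continuous function on the laws on that set. Then $\mathbb Ef(\mathrm{law}(\xi\mid\zeta))$ is uniformly continuous in the joint law of $(\xi,\zeta)$, in total variation, whatever the range of $\zeta$. Indeed, if $f$ is Lipschitz then so is its homogeneous extension of degree one, and the expectation is the integral of that extension applied to the vector of densities. The general case follows by uniform approximation. In particular, (E3) applies to $H(\xi\mid\zeta)$.

A *random flag* consists of random variables $u,y,v,w\in q^{-n}\mathbb Z\cap[-100,100]$ on a finite probability space, with
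$$|y-w-uv|\le100q^{-n}.$$
Put $p=(u,y)$, $\ell=(v,w)$ and $z_b=y-[v]_bu$. Then
$$z_b=w+(v-[v]_b)[u]_a+(u-[u]_a)(v-[v]_b)+O(q^{-n}).\tag{1}$$
Define
$$\phi(a)=H([u]_{a+1}\mid[u]_a,\ell),\qquad\psi(b)=H([v]_{b+1}\mid[v]_b,p),$$
$$\tau(a,b,c)=H([z_b]_c\mid[z_b]_{c-1},[u]_a,[v]_b),\qquad\tau(a,b)=\tau(a,b,a+b).$$
All these numbers lie in $[0,1]$.

The *dual flag* is $(v,-w,u,-y)$. Duality exchanges $\phi$ and $\psi$, and replaces $z_b$ by $z'_a=-w-[u]_av$. For $a+b\le n$, (1) gives $z_b+z'_a=-[u]_a[v]_b+O(q^{-a-b})$. By (E1), the dual quantity $\tau'(b,a)$ equals $\tau(a,b)+O(\eta^2)$.

## 3. Branching scales add

**Lemma 5.** There is $\kappa=\kappa(q)\in(0,1)$ with the following property. Let $U,V\in[0,1)$ be finitely valued random variables, and let $Y,W$ be real random variables. Suppose that
$$|Y-W-UV|\le\kappa,\qquad I(V;U,Y)\le\kappa^2,\qquad I(U;V,W)\le\kappa^2,$$
and that $H([U]_2),H([V]_2)\ge\eta/2$. Then $H([Y]_0\mid[Y]_{-1})\ge1-O(\eta^2)$.

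*Proof.* For a signed measure $\mu$, put $\|\mu\|=\|\mu*1_{[0,1]}\|_{L^1}$. This norm is translation invariant and is bounded by the total variation norm. Let $T_x$ denote translation by $x$.

Let $p_i=P(U=i)$ and $r_j=P(V=j)$, and let $p_{ij}$ be the joint probabilities. Let $\mu_i$ be the law of $Y$ given $U=i$, and $\nu_j$ the law of $W$ given $V=j$. Let $\mu_{ij},\nu_{ij}$ be the laws of $Y,W$ given both values. By Pinsker's inequality,
$$\sum_{i,j}\|p_{ij}\mu_{ij}-p_ir_j\mu_i\|+\sum_{i,j}\|p_{ij}\nu_{ij}-p_ir_j\nu_j\|=O_q(\kappa).$$
The first hypothesis gives $\|\mu_{ij}-T_{i\cdot j}\nu_{ij}\|\le2\kappa$. Hence
$$\sum_{i,j}p_ir_j\|\mu_i-T_{i\cdot j}\nu_j\|=O_q(\kappa).$$
Applying this along the cycle $(i,j),(i',j),(i',j'),(i,j')$ gives
$$\sum_{i,i',j,j'}p_ip_{i'}r_jr_{j'}\|\mu_i-T_{(i-i')(j-j')}\mu_i\|=O_q(\kappa).\tag{2}$$

For every $x$ we have $\eta/2\le H([U]_2)\le\log6+2P(|U-x|\ge q^{-2})$. So $P(|U-x|\ge q^{-2})\ge1/q$, and the same holds for $V$. By (2), there are $t_i\in[q^{-4},1]$ with $\sum_ip_i\|\mu_i-T_{t_i}\mu_i\|=O_q(\kappa)$.

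Put $Q=q^5$. It follows that the law of $Y$ is within $O_q(\kappa)$, in the norm $\|\cdot\|$, of
$$\sum_ip_i\frac1Q\sum_{k=0}^{Q-1}T_{kt_i}\mu_i.$$
This is a mixture of uniform measures on $Q$-term progressions with step $t\in[q^{-4},1]$.

After convolution with $1_{[0,1]}$, such a uniform measure gives mass at most $3/(Qt)$ to each unit interval. Its support meets at most $4Qt/q$ grid intervals of length $q$. So it has $H([\cdot]_0\mid[\cdot]_{-1})\ge1-\log12$. Conditional entropy is concave in the joint law, so the smoothed mixture satisfies the same bound.

If $\kappa$ is small, (E3) gives the bound $1-O(\eta^2)$ for $Y$ plus an independent uniform variable on $[0,1]$. By (E1) it holds for $Y$. ∎

For a set $\mathcal I$ of nonnegative integers, write $\mathcal I^*=(\mathcal I\cup(\mathcal I-1))\cap[0,\infty)$.

**Proposition 6.** Consider a random flag and an event $G$ with $P(G)\ge1/2$. There are an event $\Omega'\subset G$ with $P(\Omega')\ge8^{-n}$ and sets $\mathcal I,\mathcal J\subset\{0,\dots,n-1\}$ such that, under $P'=P(\cdot\mid\Omega')$,
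$$\phi(a)\le\eta\ \text{ for }a\notin\mathcal I,\qquad\psi(b)\le\eta\ \text{ for }b\notin\mathcal J,\tag{3}$$
$$\sum_{\substack{a\in\mathcal I^*,\ b\in\mathcal J^*\\a+b\le n}}(1-\tau(a,b))=O(\eta n^2).\tag{4}$$

*Proof.* **Step 1: the sets of scales.** To each sample point attach the two subsets
$$\{a:P([u]_{a+1}\mid[u]_a,\ell)\le q^{-\eta}\},\qquad\{b:P([v]_{b+1}\mid[v]_b,p)\le q^{-\eta}\}$$
of $\{0,\dots,n-1\}$. There are $4^n$ possible pairs. Let $(\mathcal I,\mathcal J)$ be the most likely pair on $G$, and let $\Omega'$ be the part of $G$ where it occurs. Then $P(\Omega')\ge8^{-n}=q^{-3\eta^2n}$. From now on we work under $P'$.

If $a\notin\mathcal I$, then $[u]_{a+1}$ takes at most $q^\eta$ values given $([u]_a,\ell)$. The same argument applies to $v$, and this proves (3).

Define
$$d(\xi\mid\zeta)=\mathbb E\big(\eta-H(\mathrm{law}(\xi\mid\zeta))\big)_+.$$
By Jensen's inequality, this increases when $\zeta$ is refined. Put $d_a=d([u]_{a+1}\mid[u]_a,\ell)$ and $d'_b=d([v]_{b+1}\mid[v]_b,p)$. By (E2),
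$$\sum_{a\in\mathcal I}d_a\le3\eta^2n,\qquad\sum_{b\in\mathcal J}d'_b\le3\eta^2n.\tag{5}$$

**Step 2: rescaling.** Choose $m\ge2$ with $102q^{-m}\le\kappa$. Then choose $K\ge m$, large in terms of $q$. Let $g,g'$ be standard Gaussians, independent of each other and of the flag. For $c=a+b\le n-m$, put
$$U=q^a([u]_{a+m}-[u]_a),\qquad V=q^b([v]_{b+m}-[v]_b),$$
$$Y=q^cz_b+g,\qquad W=q^c\big(w+(v-[v]_b)[u]_a\big)+g.$$
By (1), whose error term is at most $100q^{-n}$, we have $|Y-W-UV|\le\kappa$.

We shall condition on one of the two coarse observations
$$\mathcal G=\big([u]_a,[v]_b,\,Y+\sqrt{q^{2K}-1}\,g'\big),\qquad\mathcal G'=\big([u]_a,[v]_b,\,W+\sqrt{q^{2K}-1}\,g'\big).$$
Since $|Y-W|\le2$, the joint laws of $(p,\ell,g,\mathcal G)$ and $(p,\ell,g,\mathcal G')$ differ by $O(q^{-K})$ in total variation. By (E3), we can fix $K=K(q)$ so that
$$I(U;V,W\mid\mathcal G)\le I(U;V,W\mid\mathcal G')+\eta\kappa^2,\qquad d([U]_2\mid\mathcal G)\le d([U]_2\mid\mathcal G')+\eta^2.\tag{6}$$

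**Step 3: telescoping.** Fix $b$, and put
$$h(a,j)=H([v]_{b+m}\mid[v]_b,[u]_a,z_b+q^{-j}g)\in[0,m].$$
This is nonincreasing in $a$. It is nonincreasing in $j$ by data processing. With $c=a+b$,
$$I(V;U,Y\mid\mathcal G)=h(a,c-K)-h(a+m,c)\le h(a,a+b-K)-h(a+K,a+b).$$
The right side is an increment, with step $K$, of the nonincreasing function $a\mapsto h(a,a+b-K)$. Its sum over $a$ is therefore at most $Km$.

Now $W=-q^c(z'_a+[u]_a[v]_b)+g$. So the same argument for the dual flag shows that $\sum_bI(U;V,W\mid\mathcal G')\le Km$ for each $a$.

Together with (6), this shows that all but $O_q(n)$ of the pairs with $a+b\le n$ satisfy $a+b\le n-m$ and
$$I(V;U,Y\mid\mathcal G)+I(U;V,W\mid\mathcal G)\le3\eta\kappa^2.\tag{7}$$

**Step 4: conclusion.** Let $(a,b)\in\mathcal I^*\times\mathcal J^*$ be such a pair. Choose $a^+\in\{a,a+1\}\cap\mathcal I$ and $b^+\in\{b,b+1\}\cap\mathcal J$.

The observation $\mathcal G$ is a function of $(p,[v]_{b^+})$ and independent noise. Hence $d([V]_2\mid\mathcal G)\le d'_{b^+}$. Likewise, $\mathcal G'$ is a function of $(\ell,[u]_{a^+})$ and independent noise, so (6) gives $d([U]_2\mid\mathcal G)\le d_{a^+}+\eta^2$.

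By (7) and Markov's inequality, the conditional law given $\mathcal G$ satisfies the hypotheses of Lemma 5 outside an event of probability $O(\eta)+2(d_{a^+}+d'_{b^+})/\eta$. Using (E1) to remove the noise $g$, we get
$$\tau(a,b)\ge H([Y]_0\mid[Y]_{-1},\mathcal G)-O(\eta^2)\ge1-O(\eta)-\frac2\eta(d_{a^+}+d'_{b^+}).$$
Summing over the pairs and using (5) proves (4). ∎

## 4. Mutual information and the sumset of scales

For $0\le b\le n$ and $1\le c\le n$, write $\tau_b(c)=\tau((c-b)_+,b,c)$. The next lemma lets us use a different $b$ for each digit $c$.

**Lemma 7.** For any random flag and any integers $0\le b_0<b_1<\dots<b_k=n$,
$$I(p;\ell)\ge H([\ell]_{b_0})-H([v]_{b_0}\mid p)+\sum_{c=b_0+1}^n\max_i\tau_{b_i}(c)-O((k+1)\eta^2n).$$

*Proof.* Let $b<b'$ be consecutive terms of the sequence, and put
$$R(c)=H([v]_{b'}\mid[v]_b,[u]_{(c-b)_+},[z_b]_c).$$
This function is nonincreasing, and
$$\begin{aligned}R(c-1)-R(c)&\ge I\big([v]_{b'};[z_b]_c\mid[z_b]_{c-1},[u]_{(c-b)_+},[v]_b\big)\\&=\tau_b(c)-H\big([z_b]_c\mid[z_b]_{c-1},[u]_{(c-b)_+},[v]_{b'}\big).\end{aligned}$$
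The conditioning in the last term determines $z_b-z_{b'}=([v]_{b'}-[v]_b)u$ up to $q^{-c}$. That term is therefore at most $\tau_{b'}(c)+O(\eta^2)$.

Since $z_b=w+O(q^{-b})$, we have $R(b_0)\le H([v]_{b'}\mid[v]_b,[w]_{b_0})+O(\eta^2)$. Also $R(n)\ge H([v]_{b'}\mid[v]_b,p)$. Thus
$$\sum_{c>b_0}(\tau_b(c)-\tau_{b'}(c))_+\le H([v]_{b'}\mid[v]_b,[w]_{b_0})-H([v]_{b'}\mid[v]_b,p)+O(\eta^2n).$$

Since $z_n=w+O(q^{-n})$, we have $\sum_{c>b_0}\tau_n(c)\le H(w\mid[w]_{b_0},v)+O(\eta^2)$. Now use $\max_i\tau_{b_i}\le\tau_n+\sum_i(\tau_{b_i}-\tau_{b_{i+1}})_+$ and the chain rule. This gives
$$\sum_{c>b_0}\max_i\tau_{b_i}(c)\le H(\ell\mid[\ell]_{b_0})-H(v\mid[v]_{b_0},p)+O((k+1)\eta^2n).$$
The lemma follows, because $I(p;\ell)=H(\ell)-H(v\mid p)-O(\eta^2)$. ∎

**Theorem 8 (sumset inequality).** Suppose that a random flag satisfies (4). Let $0<\rho<1$ and $0\le b_0\le n$. Let $\Sigma$ be the set of integers $c\le n$ with at least $\rho n$ representations $c=a+b$, where $a\in\mathcal I^*$, $b\in\mathcal J^*$ and $b\ge b_0$. Then
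$$I(p;\ell)\ge H([\ell]_{b_0})-H([v]_{b_0}\mid p)+\#\Sigma-O(\eta n/\rho).$$

*Proof.* Sample $\lceil1/\eta\rceil$ integers independently and uniformly from $\{0,\dots,n-1\}$. Discard those below $b_0$, and adjoin $b_0$ and $n$. This gives a sequence $(b_i)$ for Lemma 7.

For $c\in\Sigma$, let $B_c$ be the set of $b$ occurring in its representations. The sample misses $B_c$ with probability at most $e^{-\rho/\eta}\le\eta/\rho$. Otherwise its first element in $B_c$ is uniform on $B_c$. Hence
$$\mathbb E\big[1-\max_i\tau_{b_i}(c)\big]\le\frac\eta\rho+\frac1{\rho n}\sum_{b\in B_c}(1-\tau(c-b,b)).$$
By (4), the sum of this over $c\in\Sigma\setminus\{b_0\}$ is $O(\eta n/\rho)$. Fix a sample that achieves this bound and apply Lemma 7. ∎

## 5. Proof of Theorem 2

We use two classical results.

**Mann's theorem [M].** Let $\mathcal A,\mathcal B$ be sets of nonnegative integers containing $0$. Suppose that $\#(\mathcal A\cap[1,x])\ge\alpha x$ and $\#(\mathcal B\cap[1,x])\ge\beta x$ for $x=1,\dots,N$. Then $\#((\mathcal A+\mathcal B)\cap[1,N])\ge\min(1,\alpha+\beta)N$.

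This finite form follows from the usual one by adjoining all integers above $N$ to both sets.

**Arithmetic removal lemma [Gr].** For every $\epsilon>0$ there is $\rho>0$ with the following property. If $a_1+a_2=a_3$ has at most $\rho n^2$ solutions with $a_i\in A_i\subset\{0,\dots,n\}$, then all solutions can be destroyed by deleting at most $\epsilon n$ elements from each $A_i$.

**Lemma 9.** For every $\gamma\in(0,1)$ there is $\rho>0$ such that the following holds for large $n$. Let $0\le N\le n$ and $\alpha,\beta\in[\gamma,1]$. Suppose that $\mathcal I,\mathcal J\subset\{0,\dots,n-1\}$ satisfy
$$\#(\mathcal I\cap[0,x))\ge\alpha x-\rho n,\qquad\#(\mathcal J\cap[0,x))\ge\beta x-\rho n\qquad(x=0,\dots,N).$$
Then at least $\min(1,\alpha+\beta)N-O(\gamma n)$ integers $c\le N$ have at least $\rho n$ representations in $\mathcal I^*+\mathcal J^*$.

*Proof.* Assume $N>9\gamma n$ and $\rho\le\gamma^2$. Call $c\in[0,N]$ *popular* if it has at least $2\rho n$ representations in $\mathcal I+\mathcal J$. Apply the removal lemma to $\mathcal I$, $\mathcal J$ and the set of unpopular $c$. For small $\rho$, we obtain subsets $\mathcal I',\mathcal J'$, each missing at most $\gamma^2n$ elements, such that all but $\gamma^2n$ elements of $D=(\mathcal I'+\mathcal J')\cap[0,N]$ are popular.

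Let $a_1$ minimize $\#(\mathcal I'\cap[0,x))-(\alpha-\gamma/2)x$ over $x=0,\dots,N$. This function vanishes at $0$ and is at least $\gamma x/2-2\gamma^2n$. So $a_1\le4\gamma n$. By minimality,
$$\#(\mathcal I'\cap[a_1,a_1+x))\ge(\alpha-\gamma/2)x\qquad(1\le x\le N-a_1).$$
In particular $a_1\in\mathcal I'$. So the set $\mathcal A=((\mathcal I'-a_1)\cap[0,\infty))+\{0,1\}$ contains $0$ and has at least $(\alpha-\gamma/2)x$ elements in $[1,x]$ for these $x$. Define $b_1$ and $\mathcal B$ in the same way from $\mathcal J'$.

Mann's theorem gives
$$\#(D+\{0,1,2\})\ge\min(1,\alpha+\beta-\gamma)(N-a_1-b_1).$$
The set $D-\{0,1,2\}$ has the same size. If $c$ is popular, then each of $c,c-1,c-2$ has at least $2\rho n-2\ge\rho n$ representations in $\mathcal I^*+\mathcal J^*$. ∎

*Proof of Theorem 2.* Put $\sigma=s/\bar s$. We may assume $\gamma<\sigma$, and it suffices to prove the bound with error $O(\gamma)$. Take $\rho$ from Lemma 9. Choose $q$ so that $\eta$ is much smaller than $\gamma\rho$. Put $\epsilon=\eta$ and $n=\lfloor\log(1/\delta)\rfloor$.

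Take a $(\delta,t,\delta^{-\epsilon})$-measure on $\mathcal L$, and move its mass in each $q^{-n}$-square to one of its atoms in that square. Sample a line from this measure. Then sample a point on the line, using a $(\delta,s,\delta^{-\epsilon})$-measure on $U_\ell$. Applying $[\cdot]_n$ to all four coordinates gives a random flag, in which the rounded line determines the original line.

Apply Proposition 6 with $G$ the whole space, and work under $P'$. By (E2),
$$H([\ell]_x)\ge tx-O(\eta n),\qquad H([u]_x\mid\ell)\ge sx-O(\eta n)\qquad(0\le x\le n).\tag{8}$$
Thinness gives $\phi(a)\le\bar s+O(\eta^2)$. Combining this with (3) and (8),
$$\#(\mathcal I\cap[0,x))\ge\sigma x-O(\eta n).$$

Put $\beta=\max(t-\omega,\gamma)\le1$. Then $t-\beta\ge\omega-\gamma$ and $\min(1,\sigma+\beta)\ge\omega$. Let $b_0$ minimize $\#(\mathcal J\cap[0,x))-\beta x$ over $x=0,\dots,n$. Then $\#(\mathcal J\cap[0,b_0))\le\beta b_0$, so (3) gives
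$$H([v]_{b_0}\mid p)\le\beta b_0+O(\eta n).$$

Minimality also gives $\#(\mathcal J\cap[b_0,b_0+x))\ge\beta x$ for $x\le n-b_0$. Apply Lemma 9 to $\mathcal I$ and $(\mathcal J-b_0)\cap[0,\infty)$, with $N=n-b_0$. It shows that the set $\Sigma$ in Theorem 8 has at least $\omega(n-b_0)-O(\gamma n)$ elements. Hence
$$I(p;\ell)\ge(t-\beta)b_0+\omega(n-b_0)-O(\gamma n)\ge\omega n-O(\gamma n).$$
Finally, by (8),
$$\log|F|_{q^{-n}}\ge H(p)=I(p;\ell)+H(p\mid\ell)\ge(\omega+s)n-O(\gamma n).$$
This proves the estimate. Sharpness is shown in Section 7. ∎

We record a projection estimate for later use. Estimates of this type are in [O, OS2, CSWZ]. Write $\pi_x(v,w)=w+xv$.

**Corollary 10.** Given $s,t,C,\gamma$, there is $\epsilon>0$ such that the following holds for small $\delta$. Let $\nu$ be a $(\delta,t,\delta^{-\epsilon})$-measure on $[0,1]^2$. Let $\mu$ be a $(\delta,s,C)$-measure on a $(\delta,s,C)$-thin subset of $[1,2]$. If sets $K_x$ satisfy $|\pi_xK_x|_\delta\le\delta^{-\min(t,1)+\gamma}$, then $\int\nu(K_x)\,d\mu(x)\le2\delta^\epsilon$.

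*Proof.* Suppose not. In each grid interval of length $\delta$, move the mass of $\mu$ to an atom that maximizes $\nu(K_x)$. This does not decrease the integral, and $\mu$ now has $O(\delta^{-s})$ atoms.

Let $U_\ell=\{x\in\operatorname{spt}\mu:\ell\in K_x\}$ and $\mathcal L=\{\ell\in\operatorname{spt}\nu:\mu(U_\ell)\ge\delta^\epsilon\}$. Then $\nu(\mathcal L)\ge\delta^\epsilon$. For small $\epsilon$, Theorem 2 with $\bar s=s$ gives $|F|_\delta\ge\delta^{-s-\min(t,1)+\gamma/2}$. But the hypothesis gives $|F|_\delta=O(\delta^{-s-\min(t,1)+\gamma})$, a contradiction. ∎

## 6. Proof of Theorem 1(a)

Write $|A+A|_\delta=\delta^{-S}$ and $|AA|_\delta=\delta^{-\Pi}$, and put $t=\min(2s,1)$. Let $\gamma>0$ be small. Choose $q$ large in terms of $s,C,\gamma$, with $\eta\le\gamma^2$. Put $n=\lfloor\log(1/\delta)\rfloor$.

Let $\mu$ be a $(\delta,s,C)$-measure on $A$, and let $X,Y,Z$ be independent with law $\mu$. The identity $X+Y=Y+Z^{-1}\cdot XZ$ gives a random flag
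$$u=[1/Z]_n,\qquad y=[X+Y]_n,\qquad v=[XZ]_n,\qquad w=[Y]_n.$$
If $AA$ is small, a typical line carries many points. If $A+A$ is small, a typical point lies on many lines.

### Step 1: almost every digit of $z_b$ has entropy at least $t$

For $1\le k<n$, let $\mathcal F_k$ be generated by $(X,[Y]_k,[Z]_k)$. Put
$$\Lambda_k=([Y]_{k+1}-[Y]_k)+X\,\frac{[Z]_{k+1}-[Z]_k}{[Z]_k},\qquad\zeta_k=[\Lambda_k]_{k+1}.$$
Call $k$ *bad* at a sample point if $P(\zeta_k\mid\mathcal F_k)>q^{-t+\gamma}$. We claim that each $k$ is bad with probability at most $\gamma$.

By thinness, the $q^{-k}$-intervals of $\mu$-mass less than $\gamma q^{-ks}/(4C)$ have total mass at most $\gamma/4$. Fix $[Y]_k$ and $[Z]_k$ outside these intervals, and let $\nu$ be the conditional law of
$$q^k\Big(\frac{[Z]_{k+1}-[Z]_k}{[Z]_k},\ [Y]_{k+1}-[Y]_k\Big).$$
This is a $(1/q,2s,O(\gamma^{-2}))$-measure. The vector is independent of $X$, and its image under $\pi_X$ is $q^k\Lambda_k$. Given $X=x$, the vectors for which $k$ is bad project into at most $q^{t-\gamma}$ grid intervals of length $1/q$. Corollary 10, applied at scale $1/q$, bounds the conditional probability that $k$ is bad by $\gamma/2$. This proves the claim.

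Let $G$ be the event that at most $2\gamma n$ indices are bad, so that $P(G)\ge1/2$. Apply Proposition 6. **From now on all entropies are computed under $P'$.** Since $\Omega'\subset G$, (E2) gives
$$\sum_{k=1}^{n-1}\big(t-H(\zeta_k\mid\mathcal F_k)\big)_+=O(\gamma n).\tag{9}$$

For both the flag and its dual,
$$\tau(a,b,k+1)\ge H(\zeta_k\mid\mathcal F_k)-O(\eta^2)\qquad(1\le a,b\le k<n).\tag{10}$$
To see this, note that $([z_b]_k,[u]_a,[v]_b)$ takes $O(1)$ values given $\mathcal F_k$, as does its dual counterpart. Up to $O(q^{-n})$,
$$z_b=X+Y-[v]_b/Z,\qquad-z'_b=Y+[u]_bXZ.$$
With $[v]_b$ and $[u]_b$ held fixed, both expressions have $Z$-derivative $X/[Z]_k+O(1/q)$ on the $q^{-k}$-interval containing $Z$. So each equals $\Lambda_k+O(q^{-k-1})$ plus a known constant. Now (10) follows from (E1).

### Step 2: counting

For $0\le b\le n$, the triple $([u]_b,[v]_b,[z_b]_b)$ determines $X,Y,Z$ up to $O(q^{-b})$. Since $P'\le8^nP$,
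$$H([u]_b,[v]_b,[z_b]_b)\ge3sb-O(\eta n).\tag{11}$$
In particular $H(p,\ell)\ge3sn-O(\eta n)$. Counting values gives
$$H(p)\le(s+S)n+O(1),\qquad H(\ell)\le(s+\Pi)n+O(1).\tag{12}$$
Since $(u,\ell)$ determines $y$ up to $O(1)$ choices, it follows that
$$\sum_a\phi(a)\ge(2s-\Pi)n-O(\eta n),\quad\text{and similarly}\quad\sum_b\psi(b)\ge(2s-S)n-O(\eta n).\tag{13}$$

The variable $u$ lies within $q^{-n}$ of $1/A$. Given $p$, the variable $v$ lies within $O(q^{-n})$ of $A/u$. So thinness gives
$$\phi(a),\psi(b)\le s+O(\eta^2).\tag{14}$$
All of (3), (4) and (9)–(14) also hold for the dual flag, with $S,\Pi$ exchanged and $\mathcal I,\mathcal J$ exchanged.

### Step 3: a chain rule

Fix $1\le b<n$ and put $a(c)=\max(b,c-b)$. Reveal information in the following order:

1. Reveal $([u]_b,[v]_b,[z_b]_b)$.
2. For $c=b+1,\dots,n$, reveal $[u]_{a(c)}$ and then $[z_b]_c$.
3. Reveal the remaining digits of $u$.

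Everything revealed is a function of $(p,[v]_b)$. Revealing $[z_b]_c$ contributes entropy $\tau(a(c),b,c)$.

Just before $[u]_{a+1}$ is revealed, we know $([u]_a,[v]_b,[z_b]_{\min(a+b,n)})$. By (1), this takes $O(1)$ values given $(\ell,[u]_a)$. So that digit contributes at least $\phi(a)-O(\eta^2)$.

With (11) and (12), we obtain
$$(s+S)n+H([v]_b\mid p)\ge3sb+\sum_{a\ge b}\phi(a)+\sum_{c=b+1}^n\tau(a(c),b,c)-O(\eta n).\tag{15}$$
Since $1\le a(c),b\le c-1$, the bound (10) applies to every term of the last sum.

Taking $b=1$ and using (9) and (13) gives $S+\Pi\ge s+t-O(\gamma)$. This proves the theorem for $s\ge1/2$.

### Step 4: the case $s<1/2$

Here $t=2s$. Put $N=\lceil\gamma n\rceil$. If $\#\mathcal I\le N$, then (3) and (13) give $\Pi\ge2s-O(\gamma)$, and we are done.

Otherwise, let $k$ be the least integer for which $\mathcal I\cap[1,k]$ or $\mathcal J\cap[1,k]$ has $N$ elements. Passing to the dual flag if necessary, assume that $\mathcal J\cap[1,k]$ does. By (4) and averaging, some $b\in\mathcal J\cap[1,k]$ satisfies
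$$\sum_{a\in\mathcal I,\ a\le n-b}(1-\tau(a,b))=O(\gamma n).\tag{16}$$
By (3) and the choice of $k$,
$$H([v]_b\mid p)=O(\gamma n),\qquad\sum_{a<b}\phi(a)=O(\gamma n).\tag{17}$$

Let $m=\#(\mathcal I\cap[b,n-b])$. In (15), use (16) for the $m$ indices $c=a+b$ with $a\in\mathcal I\cap[b,n-b]$. Use (9) and (10) for the other indices. With (13) and (17), this gives
$$(s+S)n\ge3sb+(2s-\Pi)n+2s(n-b)+(1-2s)m-O(\gamma n).$$
Equivalently,
$$(S+\Pi-3s)n\ge sb+(1-2s)m-O(\gamma n).\tag{18}$$

On the other hand, $\mathcal I$ has at most $m+b$ elements in $[b,n)$. So (3), (13), (14) and (17) give
$$(2s-\Pi)n\le s(b+m)+O(\gamma n).\tag{19}$$

Put $\lambda=\min\{1,(1-2s)/s\}$, so that $sb+(1-2s)m\ge\lambda s(b+m)$. Combining (18) and (19),
$$S+(1+\lambda)\Pi\ge(3+2\lambda)s-O(\gamma).$$
Hence
$$\max(S,\Pi)\ge\frac{3+2\lambda}{2+\lambda}\,s-O(\gamma).$$
For $s\le1/3$ we have $\lambda=1$, and the main term is $5s/3$. For $1/3\le s<1/2$ we have $\lambda=1/s-2$, and it is $2s-s^2$. ∎

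## 7. Examples

Let $M$ be a large integer and put $r=M^{-1/s}$. Since $s<1$, we may assume $Mr\le1/100$.

Suppose that the points of a set $A$ are indexed by the words of length $n$ in $M$ letters. Suppose also that two points whose words first differ in position $j$ are at distance $\asymp_Mr^j$. Then $A$, with its uniform measure, is $(\delta,s,C(M))$-regular for all $\delta\ge r^n$. With infinite words, $A$ is Ahlfors $s$-regular.

Given $\delta$, we take $n$ with $r^n\le\delta<r^{n-1}$. For large $M$, a factor $O(1)^n$ is then at most $\delta^{-\gamma/2}$.

### Theorem 1(b) for $s\le1/2$

As in Balog and Wooley [BW], we multiply an additively structured set by a multiplicatively structured one. Here the two sets live on different ranges of scales. Let
$$Q_k=\Big\{\sum_{j=1}^kd_jr^j:d_j\in\{0,\dots,M-1\}\Big\},$$
so that $\#(Q_k+Q_k)\le(2M)^k$. Put $\alpha=\min(2/3,1-s)\ge1/2$ and $k=\lceil\alpha n\rceil$. Define
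$$A=\{(1+a)e^{r^kg}:a\in Q_k,\ g\in Q_{n-k}\}.$$
Indexing a point by the digits of $a$ followed by those of $g$ shows that $A$ is regular. Clearly $\#(AA)\le M^{2k}(2M)^{n-k}$.

Since $2k\ge n$, every element of $A+A$ has the form
$$2+a+a'+r^k\big((1+a)g+(1+a')g'\big)+O(r^n).$$
There are at most $(2M)^k$ choices of $a+a'$. Fix one. The remaining term lies in an interval of length $O(r^k)$. It is also determined up to $O(r^n)$ by $g$, $g'$ and the first $n-k$ digits of $a$. Hence
$$|A+A|_{r^n}=O\big((2M)^k\min\{r^{-(n-k)},M^{3(n-k)}\}\big).$$
Up to $\gamma$, the exponents of $AA$ and $A+A$ are at most $s(1+\alpha)$ and $s\alpha+(1-\alpha)\min(1,3s)$. Both equal $\theta(s)$. ∎

### Theorem 1(b) for $s>1/2$

This is a regular version of Garaev's example [Ga]; compare [MO]. Put $\theta=(1+s)/2$ and $h=r^\theta/100$. Starting from $[1,2]$, we build a tree of intervals whose level $j$ has length $r^j$.

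In the left half of an interval of level $j$, choose $x$ with $\ln x\in(r^j/10)\mathbb Z$. The children are the intervals $[y,y+r^{j+1}]$, where $y$ runs over the first $M$ points of $hr^j\mathbb Z$ to the right of $x$. Since $Mh=r^{1-\theta}/100$, for large $M$ the children lie within $r^{j+1-\theta}$ of $x$ and are $hr^j/2$-separated. The limit set $A$ is therefore Ahlfors $s$-regular.

For every $j$, the set $A+A$ lies within $2r^{j+1}$ of $hr^j\mathbb Z$. The set $\ln(AA)$ lies within $2r^{j+1-\theta}$ of $(r^j/10)\mathbb Z$. So the part of either set in any interval of length $r^j$ is covered by $O(r^{-\theta})$ intervals of length $r^{j+1}$. Both covering numbers at scale $r^n$ are thus at most $O(1)^nr^{-\theta n}$. ∎

### Proposition 4(a)

Let $N=\lceil\delta^{-s/2}\rceil$ and
$$A=\Big\{\Big(1+\frac i{4N}\Big)\Big(1+\frac{\delta^{1/2}j}{100N}\Big):0\le i,j<N\Big\}.$$
For small $\delta$, these $N^2$ points are $\delta$-separated. A ball of radius $R\in[\delta^{1/2},1]$ contains a proportion $O(R+1/N)$ of them. A ball of radius $R\in[\delta,\delta^{1/2}]$ contains a proportion $O(N^{-1}(R\delta^{-1/2}+1/N))$. Both quantities are $O(R^s)$.

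Every sum has the form $2+i/(4N)+\delta^{1/2}k/(400N^2)$ with integers $0\le i<2N$ and $0\le k<10N^2$. Every product is determined up to $O(\delta)$ by $i$, $i'$ and $j+j'$. Both counts are $O(N^3)$. ∎

### Proposition 4(b)

For digits $d_j\in\{0,\dots,M-1\}$, put $x_0=1$ and
$$x_j=x_{j-1}+d_jr^j\quad(j\text{ even}),\qquad x_j=x_{j-1}(1+d_jr^j)\quad(j\text{ odd}).$$
The set $A$ of limits $x=\lim x_j$ is Ahlfors $s$-regular.

Let $e$ and $o$ be the sums of $d_jr^j$ over the even and the odd $j\in(2k,4k]$, respectively. Then
$$x=x_{2k}+e+x_{2k}\,o+O(r^{4k}).$$
Up to $O(r^{4k})$, the sum $x+x'$ is determined by $(x_{2k},x'_{2k},o,o',e+e')$. The product $xx'$ is determined to the same accuracy by $(x_{2k},x'_{2k},e,e',o+o')$. Each list takes at most $2^kM^{7k}$ values. So both upper box dimensions are at most $7s/4+s\ln2/(4\ln M)$. ∎

### Sharpness of Theorem 2

We thin out Wolff's lattice example [W]. Put $\sigma=s/\bar s$ and $N_1=\lceil\delta^{-\sigma}\rceil$. Round an Ahlfors $\bar s$-regular subset of $[0,1]$ to $N_1^{-1}\mathbb Z$, and call the result $U$. It has $\asymp\delta^{-s}$ points, it is a $(\delta,s,O(1))$-set, and it is $(\delta,\bar s,O(1))$-thin. Take $U_\ell=U$ for every line.

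Any $(\delta,t,O(1))$-set of $O(\delta^{-t})$ lines then gives $|F|_\delta=O(\delta^{-s-\min(t,1)})$. This proves sharpness unless $\sigma<t<2-\sigma$.

In that range, put $N_2=\lceil\delta^{-(t-\sigma)/2}\rceil$ and
$$\mathcal L=\big(N_2^{-1}\mathbb Z\times(N_1N_2)^{-1}\mathbb Z\big)\cap[0,1]^2.$$
This is a $(\delta,t,O(1))$-set. Since $F\subset U\times((N_1N_2)^{-1}\mathbb Z\cap[0,2])$, we get $|F|_\delta=O(\delta^{-s-(t+\sigma)/2})$. ∎
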